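# Bubble crystals for 2D fermions in a partially filled high Landau level

Claude

*Autonomous unpublished manuscript*

**Abstract.** The re-entrant quantum Hall effect is attributed to "bubble" crystals, in which each lattice site carries several electrons. We derive these crystals from the many-body problem. We consider planar fermions with a short range repulsion, such as a screened Coulomb potential, which fill $q$ Landau levels and a small fraction of the next one. We prove that, as $q\to\infty$ and the filling tends to zero, ground states crystallise once the cyclotron orbits reach close packing. They converge to a triangular lattice whose spacing is the cyclotron diameter, with an integer quantum Hall droplet on each site. We also compute the ground state energy to leading order.

## 1. Context and result

### 1.1 Model

In a strong magnetic field, a planar Fermi gas fills some number $q$ of Landau levels, and the remaining particles are organised by their interaction alone. Mean-field limits of this problem were derived by Lieb, Solovej and Yngvason [1], and by Périce [2], who isolated the partially filled level. His limit is an electrostatic functional. For an interaction of positive type and no external potential it is minimised by a constant density, so it does not distinguish the quantum Hall phases.

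For large $q$, Koulakov, Fogler and Shklovskii [3, 4] predicted from Hartree–Fock theory that the electrons form stripes near half filling and, at lower filling, gather into bubbles arranged on a triangular lattice. Fogler and Koulakov [5] proposed a wave function in which each bubble is a filled droplet. Moessner and Chalker [6] justified Hartree–Fock theory diagrammatically as $q\to\infty$, at high temperature or on a cylinder of fixed circumference. For the infinite system at zero temperature, they left open both the Hartree–Fock minimiser and the role of quantum fluctuations. Bubble phases are supported by numerics [7] and experiments [8, 9].

On the rigorous side, the spectral gap of the Laughlin liquid was recently established [10]. Crystallisation and pattern formation in the plane are known for certain classical energies [11–14]. We know of no earlier proof of a bubble phase. Our goal is to prove one, starting from the quantum Hamiltonian and making no ansatz on the state.

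**Notation 1.1 (Model).** Let $q\in\mathbb N$ and $h=1/(2q+1)$. The unit of length is the cyclotron radius of level $q$, so the magnetic length is $\sqrt h$. On $\mathbb T=\mathbb R^2/L\mathbb Z^2$, with $d=L^2/(2\pi h)\in\mathbb N$, consider
$$\mathscr L=\Big(i\nabla+\frac{x^\perp}{2h}\Big)^2=\frac2h\Big(a^*a+\frac12\Big)$$
with magnetic periodic boundary conditions [2]. Its eigenspaces $n\mathrm{LL}$, $n\ge0$, have dimension $d$. Fix a radial potential with
$$w\ge0,\qquad 0<\int_{\mathbb R^2}(1+|y|^2)\,w(y)\,dy<\infty ,$$
and set
$$w_h=w(\cdot/h),\qquad \mathscr W=\sum_{i<j}\sum_{n\in L\mathbb Z^2}w_h(x_i-x_j+n).$$
The Hamiltonian $H$ is the compression of $\mathscr W$ to the fermionic Fock space over $q\mathrm{LL}$. Its lowest eigenvalue with $N$ particles is $E(N)$. A *state* is a density matrix on this Fock space that commutes with the particle number $\mathcal N$.

Examples of $w$ are the Yukawa potential and the Coulomb potential between two metallic gates, with any screening length. Corollary 1.8 relates $H$ to the full Schrödinger operator.

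**Notation 1.2 (Scaling).** Put
$$r=\frac Nd,\qquad \bar M=\frac{2\sqrt3\,N}{L^2}=\frac{\sqrt3}{\pi}(2q+1)\,r,\qquad \ell=\sqrt{h\bar M},\qquad \varepsilon=\frac{h^{5/2}}{2(2\pi)^{3/2}}\int|y|^2w(y)\,dy .$$
All limits are taken along an arbitrary sequence such that
$$q\to\infty,\qquad L\to\infty,\qquad r\to0,\qquad \bar M\to M_*\in[1,\infty].$$
In particular $\ell\to0$. Constants $C,c>0$ may depend on $w$ and on auxiliary parameters that are kept fixed.

The number $\bar M$ counts the particles per cell of the triangular lattice of spacing $2$. No relation between $L$ and $q$ is imposed, so the thermodynamic limit may be taken first.

### 1.2 Limit model

In the limit, each lattice site carries a few-body problem that does not depend on $w$.

**Notation 1.3 (One bubble).** Identify the lowest Landau level of the plane with the entire functions of $z=x/\sqrt{2h}$ that are square integrable against $e^{-|z|^2}$. Let $b^*=z$ and $b=\partial_z$. The relative angular momentum $m_{ij}=\frac12(b_i-b_j)^*(b_i-b_j)$ of two fermions is odd. Define $v_m$ by
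$$\sum_{m\text{ odd}}v_mt^m=t(1-t^2)^{-3/2},$$
so that $v_1=1$, $v_3=3/2$, and $v_m\sim\sqrt{2m/\pi}$ is increasing. Let $e_M$ be the ground state energy of
$$H_M=\sum_{1\le i<j\le M}v_{m_{ij}}$$
on antisymmetric functions, with $e_0=e_1=0$. Let $e(t)$, $t\geq 0$, be the piecewise linear interpolation of $(e_M)$.

**Theorem 1.4 (Ground state of one bubble).** *The ground states of $H_M$ are exactly the droplets*
$$f(z_1+\dots+z_M)\prod_{i<j}(z_i-z_j),$$
*and there is a spectral gap $\gamma_M\in(0,1]$ above them. If $\xi_1,\dots,\xi_M$ are the eigenvalues of a random Hermitian matrix with density proportional to $e^{-\operatorname{Tr}X^2}$, then*
$$e_M=\sqrt{\pi/8}\;\mathbb E\sum_{i<j}|\xi_i-\xi_j| .$$
*Moreover $e_{M+1}-2e_M+e_{M-1}\ge1$ for $M\geq1$, and $e_M\sim e_\infty M^{5/2}$ with $e_\infty=64/(45\pi^{3/2})$.*

### 1.3 Main results

**Theorem 1.5 (Ground state energy).** *With Notations 1.1–1.3,*
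$$E(N)=\varepsilon\,\frac{L^2}{2\sqrt3}\Big(e(\bar M)+o(\bar M^{5/2})\Big).$$

The limiting energy has a kink at each integer value of $\bar M$. These values correspond to the crystals with $1,2,3,\dots$ electrons per site.

**Notation 1.6 (Guiding centres).** The operator $a^q/\sqrt{q!}$ maps $q\mathrm{LL}$ unitarily onto $0\mathrm{LL}$. Transporting a state by this map and measuring positions gives a random set $\{x_i\}\subset\mathbb T$, the *guiding centres*. We write $\mathbb E$ for its expectation. With $X$ uniform and independent, define the stationary random measure
$$\rho=\frac1{\bar M}\sum_i\sum_{n\in L\mathbb Z^2}\delta_{x_i+n+X}.$$
A *typical particle* is sampled according to $\mathbb E^0f=\langle\mathcal N\rangle^{-1}\mathbb E\sum_if(i)$. Its *cluster* is $\mathcal C_i=\{j:|x_j-x_i|<1\}$, distances being taken on the torus.

A sequence of states has *low energy* if
$$\langle\mathcal N\rangle/N\to1,\qquad \langle H\rangle\le E(N)+o(\varepsilon\bar M^{3/2}N).$$

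**Theorem 1.7 (Crystallisation).** *Consider ground states, or any low energy sequence.*

*a) The measures $\rho$ are tight in the vague topology. Every limit in law is almost surely of the form*
$$\sum_{\lambda\in\mathcal T}m_\lambda\delta_\lambda ,$$
*where $\mathcal T$ is a rotated and translated copy of the triangular lattice $2\mathbb Z+2e^{i\pi/3}\mathbb Z$.*

*b) If $M_*<\infty$, then $M_*m_\lambda\in\{\lfloor M_*\rfloor,\lceil M_*\rceil\}$ for all $\lambda$. With probability tending to one, the size $M$ of a typical cluster is one of these integers. Given $M$, the law of the points $(x_j/\sqrt{2h})_{j\in\mathcal C_i}$, modulo translations, converges in total variation to that of the Ginibre ensemble, whose density is proportional to*
$$\prod_{j<k}|z_j-z_k|^2\,e^{-\sum_j|z_j|^2}.$$

*c) If $M_*=\infty$, then $m_\lambda=1$ for all $\lambda$. Under $\mathbb E^0$ the measures*
$$\mu_i=\bar M^{-1}\sum_{j\in\mathcal C_i}\delta_{(x_j-x_i)/\ell}$$
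*are tight, and every limit is almost surely the uniform probability on a disc of radius $\sqrt2$.*

Thus, although $w$ is repulsive, the electrons gather into bubbles, and the cyclotron orbits around the bubbles form the densest packing of circles. In b) each bubble has the distribution given by the wave function of [5]. In c) it is a disc in which level $q$ is completely filled.

**Corollary 1.8 (The Schrödinger operator).** *There are $g_q>0$, depending only on $q$ and $w$, with the following property. Let $0<g\le g_q$, and take ground states of*
$$\sum_j\mathscr L_j+g\,\mathscr W\qquad\text{on}\quad\bigwedge\nolimits^{qd+N}L^2(\mathbb T).$$
*Then their restrictions to $q\mathrm{LL}$ have low energy, so Theorem 1.7 applies to them. The expected number of holes below level $q$ and of particles above it is $o(N)$.*

Theorem 1.7 also applies to Gibbs states of $H$ at temperatures $T\ll\varepsilon\bar M^{3/2}/\log(e/r)$, because their entropy is at most $N\log(e/r)$. Particle-hole conjugation changes $H$ by an affine function of $\mathcal N$, so holes crystallise in the same way as $r\to1$.

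These are limit theorems: we do not claim long-range order at fixed $q$. We treat neither the unscreened Coulomb potential nor the stripes expected near $r=1/2$. For non-integer $M_*$ we do not determine how the two bubble sizes are distributed over the lattice.

### 1.4 Scaling

In our units the Fermi wave number is $1/h$, and the range of $w_h$ is comparable to the Fermi wavelength. The limit $q\to\infty$ is therefore the one in which the density and the potential are fixed and the magnetic field decreases. Four lengths appear:
$$\underbrace{h}_{\text{range of }w_h}\ll\underbrace{\sqrt h}_{\text{magnetic length}}\lesssim\underbrace{\ell}_{\text{bubble}}\ll\underbrace{1}_{\text{orbit}} .$$

Two electrons whose guiding centres are more than $2$ apart have disjoint orbits and hardly interact. If the orbits nearly coincide, the electrons meet with nearly equal momenta, and antisymmetry suppresses the interaction. All intermediate distances are expensive. When there is no room left for disjoint orbits, it is thus best to superpose them on as many mutually disjoint circles as possible.

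### 1.5 Organisation of the paper

Section 2 expresses $H$ through Haldane's pseudopotentials [15]. Section 3 proves Theorem 1.4 from a convexity inequality for Gaussian measures. Section 4 localises a many-body state in cells slightly larger than a bubble. Section 5 gives the upper and lower energy bounds and proves Theorems 1.5 and 1.7. Section 6 contains the proofs of Lemma 2.3 and Corollary 1.8.

## 2. Quantization

### 2.1 Planar orbitals

Let $\varphi_{jm}$ be the orbital of the plane with Landau level $j$ and guiding centre index $m$, for a magnetic length $l$. Then
$$|\varphi_{jm}(x)|^2=\frac{p_{jm}(|x|^2/2l^2)}{2\pi l^2},\qquad p_{jm}(s)=\frac{n!}{(n+\alpha)!}\,s^\alpha L^{(\alpha)}_n(s)^2e^{-s},$$
where $n=\min(j,m)$ and $\alpha=|j-m|$. Also $p_{jm}(s)=|\langle j|e^{\sqrt s(b^*-b)}|m\rangle|^2$, see [16]. Hence the squared overlap of $\varphi_{jk}$ with the magnetic translate of $\varphi_{jk'}$ by $\lambda$ is $p_{kk'}(|\lambda|^2/2l^2)$. The same representation gives
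$$\sum_jp_{jm}(s)=1,\qquad\sum_j(j-m)^2p_{jm}(s)=(2m+1)s+s^2. \tag{2.1}$$
We also use the classical generating function
$$\sum_{j,m}t_1^jt_2^m\,p_{jm}(s)=\frac1{1-t_1t_2}\exp\Big(-s\,\frac{(1-t_1)(1-t_2)}{1-t_1t_2}\Big),\qquad 0\le t_1,t_2<1. \tag{2.2}$$

### 2.2 Pseudopotentials

For even $j$ let $B_j=2^{-j}\binom j{j/2}\asymp(j+1)^{-1/2}$. For odd $m$,
$$v_m=B_0+B_2+\dots+B_{m-1}=mB_{m-1}=(m+1)B_{m+1}. \tag{2.3}$$
Put $c_j=B_jB_{2q-j}$ for even $j\in[0,2q]$, and $c_j=0$ otherwise.

**Lemma 2.1 (Decomposition by angular momentum).** *To each state correspond numbers $n_m\ge0$, $m$ odd, such that*
$$\langle H\rangle=\sum_mV_mn_m,\qquad V_m=\frac h{4\pi}\int w(y)\sum_jc_j\,p_{jm}\Big(\frac{h|y|^2}4\Big)dy, \tag{2.4}$$
*and, for every function $u\ge0$,*
$$\mathbb E\sum_{i<j}\sum_{n\in L\mathbb Z^2}u\Big(\frac{|x_i-x_j+n|^2}{4h}\Big)=\sum_mn_m\int_0^\infty u(s)\frac{s^me^{-s}}{m!}\,ds. \tag{2.5}$$
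*The same formulas hold on the plane, without periodisation.*

*Proof.* By linearity, and by freezing the other variables, it suffices to consider a wave function $\Psi$ of two particles. Let $\tilde\Psi$ be its image in $0\mathrm{LL}$, extended to $\mathbb R^4$ by magnetic periodicity. Use the variables $Z=(x_1+x_2)/2$ and $y=x_1-x_2$. The operators $a_\pm=(a_1\pm a_2)/\sqrt2$ act on $Z$ and $y$ respectively, and the magnetic length for $y$ is $\sqrt{2h}$. A Taylor expansion gives
$$\tilde\Psi=\sum_{m\text{ odd}}\Psi_m(Z)\,\varphi_{0m}(y),$$
where $\Psi_m$ is magnetic periodic for the doubled field and $a_+\Psi_m=0$. Set $n_m=\int_{\mathbb T}|\Psi_m|^2$. Since $a_1^*a_2^*=\frac12(a_+^{*2}-a_-^{*2})$, the binomial formula gives
$$\Psi=\sum_{j,m}\pm\sqrt{c_j}\;\frac{(a_+^*)^{2q-j}\Psi_m}{\sqrt{(2q-j)!}}(Z)\;\varphi_{jm}(y).$$
Unfolding the periodisation, the energy is the integral of $w_h(y)|\Psi|^2$ over $Z\in\mathbb T$ and $y\in\mathbb R^2$. Integration in $Z$ separates the values of $j$. Integration over the angle of $y$ then separates the values of $m$. This is (2.4), and the same computation with $q=0$ gives (2.5). ∎

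**Lemma 2.2 (Pauli principle).** *The correlation functions of the guiding centres satisfy*
$$\rho^{(k+1)}(x,y_1,\dots,y_k)\le\rho^{(1)}(x)\Big(\frac{1+o(1)}{2\pi h}\Big)^k. \tag{2.6}$$
*Moreover $n_m\le Cm\langle\mathcal N\rangle$.*

*Proof.* The squared norm of the $0\mathrm{LL}$ field operator at a point is the diagonal of the projection kernel. This is at most $(2\pi h)^{-1}\sum_{n\in L\mathbb Z^2}e^{-|n|^2/4h}$, which gives (2.6). For the second claim take $u(s)=e^{-s/m}$ in (2.5). The coefficient of $n_m$ is $(1+1/m)^{-m-1}\ge1/4$, and the left side is at most $Cm\langle\mathcal N\rangle$ by (2.6). ∎

**Lemma 2.3 (Pseudopotentials of a high level).** *If $h\to0$ and $hm\to0$, with $m$ odd, then $V_m/(\varepsilon v_m)\to1$. Moreover $V_m\ge c\,\varepsilon v_m$ for large $q$ and all odd $m\le2q+1$.*

The numbers $v_m$ come from a non-negative potential acting on the guiding centres. Define the increasing function
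$$U(s)=\frac2\pi\int_0^1\big(1-e^{-(1/t-1)s}\big)(1-t^2)^{-3/2}\,dt .$$
By (2.3) and Wallis' integrals, for odd $m$,
$$\int_0^\infty U(s)\frac{s^me^{-s}}{m!}\,ds=\frac2\pi\int_0^1\frac{1-t^{m+1}}{(1-t^2)^{3/2}}\,dt=v_m. \tag{2.7}$$
Using $1/t-1$ as the integration variable, one finds
$$U(s)\le C\sqrt s,\qquad U(s)\sim\sqrt{2s/\pi}\quad(s\to\infty). \tag{2.8}$$
We write $U_{ij}=U(|x_i-x_j|^2/4h)$.

## 3. A Gaussian convexity inequality

The following lemma uses interpolation along the Ornstein–Uhlenbeck semigroup, as do the related correlation inequalities of [17, 18].

**Lemma 3.1.** *Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$ and $\mathcal L=\Delta-x\cdot\nabla$. Let $P$ be a real polynomial with $\mathcal LP=-\kappa P$ and $\int P^2d\gamma=1$. For a convex Lipschitz function $F$, with $F_t=e^{t\mathcal L}F$,*
$$\int FP^2\,d\gamma-\int F\,d\gamma=4\int_0^\infty t\int\nabla P\cdot(\nabla^2F_t)\nabla P\;d\gamma\,dt\ \ge\ 0. \tag{3.1}$$

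*Proof.* We have $\mathcal L(P^2)=2|\nabla P|^2-2\kappa P^2$. Two integrations by parts give
$$\int\nabla P\cdot(\nabla^2F_t)\nabla P\,d\gamma=\frac12\int\nabla F_t\cdot\nabla\big(\kappa P^2-|\nabla P|^2\big)d\gamma=\frac14\int\mathcal LF_t\;\mathcal L(P^2)\,d\gamma .$$
The last expression is $G''(t)/4$, where $G(t)=\int F_tP^2d\gamma$. As $P^2$ is a polynomial, $G$ is $\int F\,d\gamma$ plus a finite sum of decaying exponentials. Thus $G(0)-G(\infty)=\int_0^\infty tG''(t)\,dt$. Finally, $F_t$ is convex by Mehler's formula. ∎

**Proof of Theorem 1.4.** *Reduction to the line.* Map $z^k/\sqrt{k!}$ to the $k$-th Hermite function of a real variable $\xi$. Since $H_M$ commutes with the total degree, we may consider states $\Phi$ of definite degree. In such a state, $|\xi_i-\xi_j|$ has the same expectation as its average under the oscillator flow. This average is the diagonal part of $|\xi_i-\xi_j|$ in the eigenbasis of $m_{ij}$. By Mehler's formula,
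$$\sum_mt^m\langle m|\,|\xi|\,|m\rangle=\pi^{-1/2}(1+t)^2(1-t^2)^{-3/2},$$
so $\langle m|\,|\xi|\,|m\rangle=2v_m/\sqrt\pi$ for odd $m$. The relative coordinate is $(\xi_i-\xi_j)/\sqrt2$, hence
$$\langle\Phi,H_M\Phi\rangle=\sqrt{\pi/8}\int F|\Phi|^2,\qquad F(\xi)=\sum_{i<j}|\xi_i-\xi_j| .$$

*Lifting to matrices.* Write $\Phi=P\Phi_0$, where $\Phi_0\propto e^{-|\xi|^2/2}\,\mathcal V(\xi)$ is normalised, $\mathcal V=\prod_{i<j}(\xi_i-\xi_j)$, and $P$ is a symmetric polynomial. We use the correspondence of [19]. The density $|\Phi_0|^2$ is the eigenvalue density of the Gaussian matrix $X$. On invariant functions, the Laplacian of Hermitian matrices is $\mathcal V^{-1}\Delta_\xi\mathcal V$. Therefore $P$, viewed as a polynomial in $X$, is an eigenfunction of the Ornstein–Uhlenbeck operator. So are its real and imaginary parts.

If $\xi_1\ge\dots\ge\xi_M$, then
$$F(X)=2\sum_{k<M}\Big(\xi_1+\dots+\xi_k-\frac kM\operatorname{Tr}X\Big).$$
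By Ky Fan's principle $F$ is a seminorm, and it vanishes only on multiples of the identity. Lemma 3.1 shows that $\Phi_0$ is a ground state, which gives the formula for $e_M$.

*Equality.* If $Y$ is not a multiple of the identity, then $F$ is not affine in the direction $Y$, so $\partial_Y^2F$ is a non-zero positive measure. Hence $\partial_Y^2F_t>0$ everywhere for $t>0$. Equality in (3.1) thus forces $P$ to depend only on $\operatorname{Tr}X$. These states are the centre of mass excitations of $\Phi_0$, that is, the droplets.

*Gap.* The relative degree $K=\frac2M\sum_{i<j}m_{ij}$ commutes with each $m_{ij}$, and $m_{ij}\le K$. Since $v_m\ge c\sqrt m$, we get $H_M\ge c\sqrt K$. Modulo the centre of mass, the eigenspaces of $K$ are finite dimensional. The spectrum of $H_M$ therefore has no finite accumulation point.

*Convexity.* Let $E_{kk'}\ge1$ be the energy of the pair $z^k\wedge z^{k'}$. The Slater determinant with orbitals $0,\dots,M-2,M$ has energy at least $e_M$, so $\sum_{k\le M-2}E_{kM}\ge e_M-e_{M-1}$. Consequently
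$$e_{M+1}-e_M=\sum_{k\le M-2}E_{kM}+E_{M-1,M}\ge e_M-e_{M-1}+1 .$$

*Large $M$.* The empirical measure of the $\xi_i/\sqrt{2M}$ converges to the semicircle law on $[-1,1]$, with bounded second moments. The mean distance for that law is $256/(45\pi^2)$, which gives $e_\infty$. ∎

Convexity and the bound $e(t)\le Ct^{5/2}$ imply
$$0\le e(t)-e(t')\le Ct^{3/2}(t-t'),\qquad0\le t'\le t. \tag{3.2}$$

## 4. Localisation

In this section we consider states with
$$\langle\mathcal N\rangle/N\to1,\qquad\langle H\rangle\le C\varepsilon\bar M^{3/2}N. \tag{4.1}$$
Choose $S\in[\ell^{1/4},2\ell^{1/4}]$ such that $L/S$ is an integer.

### 4.1 A classical lower bound

**Proposition 4.1.** *Fix $\eta\in(0,1/2]$ and let $u_*=U(S^2/h)$. Then*
$$\mathbb E\sum_{i<j}\min(U_{ij},u_*)\,\mathbb 1_{|x_i-x_j|\le2-\eta}\le\frac{\langle H\rangle}\varepsilon+o(\bar M^{3/2}N). \tag{4.2}$$
*Moreover,*
$$\mathbb E\,\#\{i<j:|x_i-x_j|\le3/2\}\le C\bar MN, \tag{4.3}$$
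$$\mathbb E\,\#\{i<j:\ell^{1/2}\le|x_i-x_j|\le2-\eta\}\le C\ell^{1/2}\bar MN. \tag{4.4}$$

*Proof.* Write the left side of (4.2) as $\sum_mu_mn_m$ using (2.5). By (2.7), $u_m\le\min(v_m,u_*)$. Let $m\le2q+1$, and let $c$ be the constant of Lemma 2.3.

- If $cv_m\ge u_*$, then $V_m\ge\varepsilon u_*$.
- Otherwise $hm\le CS^2\to0$, so $V_m\ge(1-o(1))\varepsilon v_m$ uniformly.

For $m>2q+1=1/h$, the potential vanishes when $s>(1-\eta/2)^2m$. A tail bound for the Gamma distribution gives $u_m\le u_*e^{-cm}$. By Lemma 2.2 these terms contribute $o(N)$. This proves (4.2).

By (2.6), the expected number of pairs at distance at most $2\ell$ is $O(\bar MN)$. By (2.8), the other pairs in (4.3) contribute at least $c\sqrt{\bar M}$ each to (4.2). Those in (4.4) contribute at least $c\,\ell^{-1/2}\sqrt{\bar M}$ each. We conclude with (4.1). ∎

### 4.2 Cells

We use a sliding localisation in the spirit of [20]. Divide $\mathbb T$ into squares $\alpha$ of side $S$, with a uniformly random origin. Let $0\le\chi_\alpha\le1$ vanish outside $\alpha$ and within distance $\ell^{1/2}$ of its boundary. We take $\chi_\alpha=1$ at the points of $\alpha$ at distance at least $2\ell^{1/2}$ from the boundary, and $|\nabla\chi_\alpha|\le\ell^{-1/2}$.

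Given the guiding centres and the grid, independently give particle $i$ the label $\alpha$ with probability $\chi_\alpha(x_i)^2$, and discard it if it gets no label. Two properties follow.

- Given the guiding centres, each particle is discarded with probability at most $C\ell^{1/4}$.
- Particles with different labels are at distance at least $\ell^{1/2}$.

Let $M_\alpha$ be the number of particles labelled $\alpha$, and let $\mathcal U_\alpha$ be the sum of $U_{ij}$ over their pairs. Inside a cell $U_{ij}\le u_*$, so (4.2) gives
$$\mathbb E\sum_\alpha\mathcal U_\alpha\le\langle H\rangle/\varepsilon+o(\bar M^{3/2}N). \tag{4.5}$$

Decompose the state into pure states of definite particle number, with images $\tilde\Psi$ in $0\mathrm{LL}$. Condition on $\tilde\Psi$, on the grid, on all labels, and on the positions $Y$ of the particles not labelled $\alpha$. The remaining positions have density $|\Phi_\alpha|^2$, where
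$$\Phi_\alpha\propto\chi_\alpha^{\otimes M_\alpha}\,\tilde\Psi(\,\cdot\,,Y)$$
is normalised and antisymmetric. We regard $\Phi_\alpha$ as a function of $M_\alpha$ points of the plane. Let $\delta_\alpha$ be its squared distance to the space of droplets.

**Proposition 4.2.** *For every fixed $\Lambda$,*
$$\mathbb E\sum_{\alpha:\,M_\alpha\le\Lambda\bar M}\big(e(M_\alpha)+\gamma_{M_\alpha}\delta_\alpha\big)\le\frac{\langle H\rangle}\varepsilon+o(\bar M^{3/2}N). \tag{4.6}$$

*Proof.* Let $\Pi$ be the projection on the lowest Landau level of the plane. Put $\mathcal N^\perp=\sum_i(1-\Pi_i)$ and $\nu_\alpha=\langle\Phi_\alpha,\mathcal N^\perp\Phi_\alpha\rangle$. We have $1-\Pi\le a^*a$, and $\|a\chi\psi\|^2=\frac h2\int|\nabla\chi|^2|\psi|^2$ when $a\psi=0$. Averaging over the conditioning,
$$\mathbb E\sum_\alpha\nu_\alpha\le\frac h2\,\mathbb E\sum_{i,\alpha}|\nabla\chi_\alpha(x_i)|^2\le\frac{ChN}\ell=\frac{C\ell N}{\bar M}. \tag{4.7}$$

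Fix a cell and drop the index $\alpha$. For $\theta\in(0,1)$,
$$\|U_{ij}^{1/2}\Phi\|^2\ge(1-\theta)\|U_{ij}^{1/2}\Pi_i\Pi_j\Phi\|^2-\theta^{-1}\|U_{ij}^{1/2}(1-\Pi_i\Pi_j)\Phi\|^2 .$$
Split the last norm into two regions. Where $x_i$ and $x_j$ are both within $2S$ of the centre of the cell, $U_{ij}\le CS/\sqrt h$, and we use
$$\|(1-\Pi_i\Pi_j)\Phi\|^2\le\langle\Phi,(2-\Pi_i-\Pi_j)\Phi\rangle .$$
Elsewhere $\Phi=0$. Since $|\Pi(x,y)|=(2\pi h)^{-1}e^{-|x-y|^2/4h}$, a Hilbert–Schmidt bound shows that this region contributes at most $C(S/\sqrt h)^5e^{-cS^2/h}\le C\sqrt h/S$.

The operator $\sum_{i<j}\Pi_i\Pi_jU_{ij}\Pi_i\Pi_j$ commutes with every $\Pi_k$. On their joint eigenspaces it acts, by (2.7), as $H_{M-\mathcal N^\perp}$ on the particles in the lowest level. The corresponding component of $\Phi$ is antisymmetric in these particles. With $P_M$ the projection on droplets, Theorem 1.4 bounds the expectation of this operator below by that of
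$$e(M-\mathcal N^\perp)+\gamma_M(\Pi^{\otimes M}-P_M).$$
Also $\delta\le\nu+\langle\Phi,(\Pi^{\otimes M}-P_M)\Phi\rangle$. Using (3.2) we obtain
$$\langle\Phi,\mathcal U\Phi\rangle\ge(1-\theta)\big(e(M)+\gamma_M\delta\big)-CM^{3/2}\nu-\frac C\theta\Big(\frac S{\sqrt h}M\nu+\frac{\sqrt h}SM^2\Big).$$

Sum over the cells with $M\le\Lambda\bar M$, and note that $S/\sqrt h\asymp\ell^{-3/4}\sqrt{\bar M}$. By (4.7), the last two terms have total expectation $O(\theta^{-1}\ell^{1/4}\sqrt{\bar M}\,N)$. Take $\theta=\ell^{1/8}$ and use (4.5). ∎

## 5. High Landau level limit

Define the convex function
$$e_*(t)=\lim\frac{e(\bar Mt)}{\bar M^{5/2}}=\begin{cases}e(M_*t)/M_*^{5/2},&M_*<\infty,\\[2pt] e_\infty t^{5/2},&M_*=\infty.\end{cases}$$
By (3.2), the functions inside the limit are uniformly Lipschitz on bounded intervals, so the convergence is locally uniform.

### 5.1 Energy upper bound

**Proposition 5.1.** $\ \limsup E(N)/(\varepsilon\bar M^{5/2}L^2)\le e_*(1)/(2\sqrt3)$.

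*Proof.* Fix $\delta\in(0,1)$. Take the points $\lambda$ of a triangular lattice of spacing $2+\delta$ that lie in $[2,L-2]^2$. Their number is
$$J=(1+O(\delta)+o(1))\,L^2/(2\sqrt3).$$
Assign to them integers $M_\lambda\in\{\lfloor N/J\rfloor,\lceil N/J\rceil\}$ with sum $N$. For $0\le k<M_\lambda$, let $\psi_{\lambda k}\in q\mathrm{LL}$ be the magnetic periodisation of $\varphi_{qk}$ translated to $\lambda$. Note that $k=o(1/h)$.

Keeping one term of (2.2), with $t_1=t_2=1/2$, gives $p_{kk'}(s)\le2^{k+k'+1}e^{-s/3}$. By Schur's test, the Gram matrix $G$ of the $\psi_{\lambda k}$ satisfies $\|G-1\|\to0$. Taking instead $t_1=1-\vartheta$ and $t_2=1/2$, with $\vartheta=\delta/8$, gives
$$p_{qk}(s)\le2^{k+1}(1-\vartheta)^{-q}e^{-\vartheta s/(1+\vartheta)}.$$
Since $q\le1/2h$, it follows that
$$|\varphi_{qk}(x)|^2\le Ce^{-c|x|^2/h}\qquad\text{for }|x|\ge1+\delta/4. \tag{5.1}$$
Together with $|\varphi_{qk}|^2\le1/(2\pi h)$, this yields $\sum_{\lambda,k}|\psi_{\lambda k}|^2\le C\bar M/h$.

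Our trial state is the normalised Slater determinant of the $\psi_{\lambda k}$. Its one-body density matrix is at most $\|G^{-1}\|\sum|\psi_{\lambda k}\rangle\langle\psi_{\lambda k}|$. Because $w\ge0$,
$$E(N)\le(1+o(1))\sum_{\{\psi,\psi'\}}\langle\psi\wedge\psi',\mathscr W\,\psi\wedge\psi'\rangle ,$$
where the sum is over pairs of orbitals and $\psi\wedge\psi'=(\psi\otimes\psi'-\psi'\otimes\psi)/\sqrt2$.

Cut off each planar orbital outside the disc of radius $1+\delta/4$ around its site, before periodising. By (5.1) and the triangle inequality, this changes the square root of the sum by $O(\sqrt Ne^{-c/h})$. Two contributions remain.

*Points in different discs*, including periodic copies, are at distance at least $\delta/2$. They contribute at most
$$CN\frac{\bar M}h\int_{|x|\ge\delta/2}w_h\le CN\bar Mh^3=o(\varepsilon\bar M^{3/2}N).$$

*Points in the same disc* contribute at most the planar energy of $\varphi_{q0}\wedge\dots\wedge\varphi_{q,M_\lambda-1}$. This state only contains relative angular momenta $m\le2M_\lambda$. By Lemmas 2.1 and 2.3 and Theorem 1.4, its energy is $(1+o(1))\,\varepsilon\,e_{M_\lambda}$.

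Finally $\sum_\lambda e_{M_\lambda}=Je(N/J)$. Use (3.2), pass to the limit, and let $\delta\to0$. ∎

### 5.2 Energy lower bound

We use the local form of Thue's theorem, due to Fejes Tóth [21]:

> If the points of a planar set are at mutual distance at least $2$, then each Voronoi cell has area at least $2\sqrt3$. Equality holds only for a regular hexagon of inradius $1$ centred at the point.

Let $\square=[0,1]^2$. Under (4.1), we have $\mathbb E\rho(\square)\to1/(2\sqrt3)$, and (4.3) gives $\mathbb E\rho(\square)^2\le C$. Thus $\rho$ is tight. Pass to a subsequence along which
$$\rho\to\rho_\infty\ \text{ in law},\qquad\frac{\langle H\rangle}{\varepsilon\bar M^{5/2}L^2}\to\mathcal E .$$
The limit is stationary, with $\mathbb E\rho_\infty(\square)=1/(2\sqrt3)$. By (4.4) and Fatou's lemma, no two points of its support are at a distance in $(0,2)$. Hence
$$\rho_\infty=\sum_{\lambda\in\mathcal T}m_\lambda\delta_\lambda,\qquad m_\lambda>0,$$
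where the points of $\mathcal T$ are at mutual distance at least $2$. If $M_*<\infty$, the numbers $M_*m_\lambda$ are integers.

**Proposition 5.2.** *We have $\mathcal E\ge e_*(1)/(2\sqrt3)$. If equality holds, then $\mathcal T$ and the $m_\lambda$ are as in Theorem 1.7. If moreover $M_*<\infty$, then*
$$\mathbb E\sum_{\alpha:\,1\le M_\alpha\le3\bar M}\delta_\alpha=o(N). \tag{5.2}$$

*Proof.* *Step 1: merging cells.* For $x\in\mathbb T$, consider the cells whose centre lies in $x+\square$. Let $N_x$ be the sum and $M'$ the largest of their numbers $M_\alpha$. Let $K_x$ count the pairs of their particles with different labels. Then
$$2K_x=N_x^2-\sum M_\alpha^2\ge N_x(N_x-M').$$
By (3.2), $e(N_x)\le e(M')+C\sqrt{N_x}\,K_x$. These pairs are among those counted in (4.4) with $\eta=1/2$, so $\mathbb E\int K_x\,dx=o(\bar MN)$. Therefore
$$\mathbb E\int_{\mathbb T}\mathbb 1_{N_x\le\Lambda\bar M}\,e(N_x)\,dx\le\mathbb E\sum_{M_\alpha\le\Lambda\bar M}e(M_\alpha)+o(\bar M^{3/2}N).$$
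The number $N_x$ differs from the number of guiding centres in $x+\square$ only through discarded particles and particles near $x+\partial\square$. The expected integral of the absolute difference is thus $O(\ell^{1/4}N)$.

Let $0\le\zeta_\Lambda\le1$ be Lipschitz, equal to $1$ on $[0,\Lambda-1]$ and to $0$ beyond $\Lambda$. By stationarity, $\rho_\infty(\partial\square)=0$ almost surely. Passing to the limit in (4.6) gives
$$\mathbb E\,(\zeta_\Lambda e_*)\big(\rho_\infty(\square)\big)+\limsup\frac1{\bar M^{5/2}L^2}\,\mathbb E\sum_{M_\alpha\le\Lambda\bar M}\gamma_{M_\alpha}\delta_\alpha\le\mathcal E. \tag{5.3}$$
Letting $\Lambda\to\infty$, we get $\mathbb E\,e_*(\rho_\infty(\square))\le\mathcal E$.

*Step 2: packing.* The square $\square$ contains at most one point of $\mathcal T$. Let $I$ be the probability that it contains one. By stationarity and Fejes Tóth's theorem,
$$1\ge\mathbb P(\mathcal T\ne\emptyset)=\mathbb E\sum_{\lambda\in\mathcal T\cap\square}|\mathrm{Vor}(\lambda)|\ge2\sqrt3\,I. \tag{5.4}$$
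By the strict convexity in Theorem 1.4, $e_*$ has a supporting line $t\mapsto\mu t-p$ at $t=1$ whose contact set is

- the point $\{1\}$, if $M_*$ is infinite or an integer;
- the interval $[\lfloor M_*\rfloor/M_*,\lceil M_*\rceil/M_*]$, otherwise.

Since $M_*\ge1$, this set does not contain $0$. As $e_*(0)=0$, we have $p>0$. Hence
$$\mathcal E\ge\mathbb E\,e_*(\rho_\infty(\square))\ge\frac\mu{2\sqrt3}-pI\ge\frac{\mu-p}{2\sqrt3}=\frac{e_*(1)}{2\sqrt3}.$$

*Step 3: equality.* Equality forces all $m_\lambda$ to lie in the contact set, and it forces equality in (5.4). Then, almost surely, $\mathcal T$ is non-empty and all its Voronoi cells are regular hexagons of inradius $1$ centred at their points. So $\mathcal T$ is a triangular lattice of spacing $2$.

Since $m_\lambda\le2$, the first term of (5.3) with $\Lambda=3$ already equals $\mathcal E$. For bounded $\bar M$ only finitely many gaps $\gamma_M$ occur, and (5.2) follows. ∎

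### 5.3 Conclusion

**Proof of Theorem 1.5.** By Proposition 5.1, ground states satisfy (4.1). Apply Proposition 5.2 along an arbitrary subsequence. ∎

**Proof of Theorem 1.7.** Low energy sequences satisfy (4.1) and give equality in Proposition 5.2. This proves a) and the statements on $m_\lambda$. For bounded continuous $f$,
$$\mathbb E^0f\big(|\mathcal C_i|/\bar M\big)=(2\sqrt3+o(1))\;\mathbb E\int_\square f\big(\rho(B(x,1))\big)\,\rho(dx).$$
The right side passes to the limit, because $\mathbb E\rho(\square)^2\le C$ and $\rho_\infty$ has no pair at distance $1$. Thus $|\mathcal C_i|/\bar M$ concentrates on the allowed values of $m_\lambda$.

A typical particle is discarded with probability $o(1)$. By (4.3) and (4.4), the expected number of particles of its cluster that are discarded or carry another label is $o(\bar M)$. We may therefore replace the cluster by the set of particles with the same label as $i$. If $M_*<\infty$, the two sets coincide with probability tending to one.

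*Proof of b).* In any droplet, the centre of mass and the relative coordinates are independent, and the latter have the Ginibre law. So the law of the relative coordinates under $|\Phi_\alpha|^2$ is within $2\sqrt{\delta_\alpha}$ of the Ginibre law in $L^1$. The claim follows from (5.2) and the Cauchy–Schwarz inequality, since there are at most $\mathcal N$ non-empty cells.

*Proof of c).* Define $\mu_i$ using the particles with the same label as $i$. Its mass tends to $1$ in probability. By (4.3), (4.5) and (2.8), $\mathbb E^0\int|y|\,d\mu_i\le C$, so the $\mu_i$ are tight. Let $\mu_\infty$ be a limit in law.

For a bounded open set $D$, (2.6) bounds the factorial moments of the number of other particles in $x_i+\ell D$. As $\bar M\to\infty$, this gives $\mathbb E\mu_\infty(D)^k\le(|D|/2\pi)^k$ for every $k$. Hence $\mu_\infty$ is almost surely a probability measure with density at most $1/2\pi$.

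Next, (4.5) and Theorem 1.5 bound the $\mathbb E^0$-mean of $\mathcal U_\alpha/M_\alpha$, for the cell of $i$, by $(e_\infty+o(1))\bar M^{3/2}$. By (2.8) and Fatou's lemma,
$$\mathbb E\iint|y-y'|\,d\mu_\infty(y)\,d\mu_\infty(y')\le2\sqrt{2\pi}\,e_\infty=\frac{128\sqrt2}{45\pi}.$$
The right side is the mean distance in a disc of radius $\sqrt2$. By the strict Riesz rearrangement inequality and the bathtub principle [22, Theorems 3.9 and 1.14], the uniform measures on such discs are the only minimisers of the mean distance among probability densities bounded by $1/2\pi$. So $\mu_\infty$ is almost surely one of them. ∎

## 6. Appendix: technical proofs

**Proof of Lemma 2.3.** We have
$$p_{m-1,m}(s)=\frac sm\,L^{(1)}_{m-1}(s)^2e^{-s},\qquad L^{(1)}_{m-1}(s)=\sum_{k\geq0}\binom m{k+1}\frac{(-s)^k}{k!}.$$
For $ms\le1$ this gives
$$p_{m-1,m}(s)=ms\,(1+O(ms)),\qquad p_{m+1,m}(s)=(m+1)s\,(1+O(ms)). \tag{6.1}$$
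It also gives $p_{m-1,m}(s)\to J_1(2\sqrt t)^2$ when $m\to\infty$ and $ms\to t$.

Let $m\le q$ be odd. For all $j$,
$$c_j\le CB_{2q},\qquad c_j\le CB_{2q}\,m^{-1/2}(j-m)^2. \tag{6.2}$$
The first bound holds because $j$ or $2q-j$ is at least $q$. If $m/2\le j\le3q/2$, the second follows from $B_j\le Cm^{-1/2}$, $B_{2q-j}\le CB_{2q}$ and $j\neq m$. For the other $j$ we have $|j-m|\ge m/2$, and it follows from the first.

By (2.1) and (6.2), treating $s\le1$ and $s>1$ separately,
$$\sum_jc_j\,p_{jm}(s)\le CB_{2q}\,v_m\,s\qquad\text{for all }s\geq0. \tag{6.3}$$
If $ms\le1$, then (2.1) and (6.1) give $\sum_{|j-m|\ge2}(j-m)^2p_{jm}(s)=O(m^2s^2)$. Using (6.2) for these $j$ and (2.3) for $j=m\pm1$,
$$\sum_jc_j\,p_{jm}(s)=v_ms\,\big(B_{2q-m+1}+B_{2q-m-1}\big)\big(1+O(ms)\big).$$
Put $s=h|y|^2/4$ and let $h\to0$, $hm\to0$. The right side is equivalent to $2v_msB_{2q}$, and $B_{2q}\sim\sqrt{2h/\pi}$. Dominated convergence in (2.4), justified by (6.3), gives $V_m\sim\varepsilon v_m$.

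If the second claim failed, it would fail along a sequence with $hm\to\tau\in(0,1]$. Along it $\varepsilon v_m\asymp h^2$. Keep only $j=m-1$ in (2.4), and use $c_{m-1}\ge B_{2q}^2\ge ch$. Fatou's lemma gives
$$\liminf\frac{V_m}{h^2}\ge c\int w(y)\,J_1(\sqrt\tau|y|)^2\,dy>0,$$
a contradiction. ∎

**Proof of Corollary 1.8.** Here constants may depend on $q$, but not on $L$ or $N$. Let $\psi_<(x)$, $\psi_\le(x)$ and $\psi_>(x)$ be the parts of the field operator $\psi(x)$ in levels $<q$, $\le q$ and $>q$. The first two have bounded norms.

Compress $\mathscr W$ to the states in which the levels below $q$ are full and those above are empty. The result is
$$H^\flat=E_0+E_1\mathcal N+H,$$
with scalars $E_0$ and $E_1$. Indeed, the one-body term commutes with the magnetic translations by $(L/d)\mathbb Z^2$, which act irreducibly on $q\mathrm{LL}$. The operator $H^\flat$ is linear in $w$, with $\|H^\flat\|\le C\|w\|_{L^1}d$ and $|E_1|\le C$.

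At fixed total particle number, the kinetic energy is a constant plus $2\mathcal X/h$, where
$$\mathcal X=\sum_{n<q}(q-n)(d-\mathcal N_n)+\sum_{n>q}(n-q)\,\mathcal N_n$$
and $\mathcal N_n$ counts the particles in level $n$. Let $\Psi$ be a ground state. The variational principle and $\mathscr W\ge0$ give
$$\langle\mathcal X\rangle\le Cgd,\qquad|\langle\mathcal N\rangle-N|\le Cgd,\qquad\langle\mathscr W\rangle\le E_0+E_1N+E(N). \tag{6.4}$$

Choose a bounded, compactly supported, radial $w'$ with $0\le w'\le w$, and denote the periodisation of $w'_h$ by $W'$. Then
$$\langle\mathscr W\rangle\ge\frac12\iint W'(x-y)\,\|\psi(y)\psi(x)\Psi\|^2\,dx\,dy .$$
Write $\psi\psi=\psi_\le\psi_\le+R$ and drop the positive term quadratic in $R$. By symmetry, each cross term has the form
$$\int\big\langle\psi_>(x)\Psi,\ d\Gamma\big(\Pi'\,W'(x-\cdot)\,\Pi_\le\big)\,\psi_\le(x)\Psi\big\rangle\,dx,$$
where $\Pi'$ is $\Pi_\le$ or $\Pi_>$. The kernel of $\Pi_\le$ has Gaussian decay. Hence $W'(x-\cdot)\Pi_\le$ is the product of the Hilbert–Schmidt operators $W'(x-\cdot)\Pi_\le e^{|\cdot-x|}$ and $e^{-|\cdot-x|}\Pi_\le$, and its trace norm is at most $C(w')$. Since $\|d\Gamma(T)\|\le\|T\|_1$ for fermions, the cross terms are bounded by $C(w')L\langle\mathcal X\rangle^{1/2}$.

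In the term containing only $\psi_\le$, move the operators $\psi_<^*$ to the right and the operators $\psi_<$ to the left. The terms in which neither remains add up to $H^\flat$ for the potential $w'$. In every other term one factor $\psi_<^*(x)$ acts directly on $\Psi$, on one side of the scalar product, and the other factors are bounded. These terms are again bounded by $C(w')L\langle\mathcal X\rangle^{1/2}$. With (6.4) we obtain
$$\langle H\rangle\le E(N)+\big(C\|w-w'\|_{L^1}+C(w')\sqrt g+Cg\big)\,d .$$

Choose first $w'$ and then $g_q$ so that, for $g\le g_q$, this error and $\langle\mathcal X\rangle$ are both at most $h^4d$. Since $N\ge cL^2$, we have $h^4d=o(\varepsilon N)$. The restricted states therefore have low energy. ∎
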